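\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zhat}{{\widehat{\Z}}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calP}{{\mathcal P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
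\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Brauer--Manin set in degree 1]{Rational points and the Brauer--Manin set on diagonal del Pezzo surfaces of degree 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational points are dense in the Brauer--Manin set for infinitely many del Pezzo surfaces
\[
w^2=z^3+Ax^6+By^6
\]
of degree $1$ and Picard rank $1$ over $\Q$. Infinitely many of these fail weak approximation, and infinitely many satisfy it. We also show that for $A=B=d^3$ there is a Brauer--Manin obstruction to weak approximation exactly when neither $d$ nor $-3d$ is a square.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over $\Q$ satisfies \defi{weak approximation} if $X(\Q)$ is dense in $X(\Aff_\Q)=X(\R)\times\prod_pX(\Q_p)$. The closure $\overline{X(\Q)}$ always lies in the Brauer--Manin set $X(\Aff_\Q)^{\Br}$. A conjecture of Colliot-Th\'el\`ene and Sansuc~\cite{CTS} predicts that
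\begin{equation}\label{E:conj}
\overline{X(\Q)}=X(\Aff_\Q)^{\Br}
\end{equation}
for every geometrically rational surface.

Del Pezzo surfaces of degree $1$ are the least understood del Pezzo surfaces in this respect. V\'arilly-Alvarado~\cite[Theorem~1.1]{VA} found minimal ones that fail weak approximation. He showed that $w^2=z^3+p^3x^6+p^3y^6$ has a Brauer--Manin obstruction when $p\ge5$ is a prime with $p\not\equiv1\bmod12$. Browning, Matthiesen and Skorobogatov~\cite[\S5]{BMS} proved~\eqref{E:conj} for some surfaces of degree $1$ with a conic bundle, and Demeio and Streeter~\cite{DS} proved weak approximation away from finitely many places for general ones with a conic bundle. A surface of Picard rank $1$ has no conic bundle. For such surfaces there are results on Zariski density~\cite{SvL,DW}, the Hilbert property~\cite{DSW2} and unirationality~\cite{CLOP}. To our knowledge, \eqref{E:conj} has not been proved for any of them.

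We first remove the hypotheses on $p$ from V\'arilly-Alvarado's theorem.

\begin{theorem}\label{T:twists}
Let $d\in\Q^*$. The surface $w^2=z^3+d^3x^6+d^3y^6$ in $\PP_\Q(1,1,2,3)$ has a Brauer--Manin obstruction to weak approximation if and only if neither $d$ nor $-3d$ is a square. In that case it has Picard rank $1$, and the obstruction is given by the quaternion algebra $(d,(z+dx^2)/x^2)$.
\end{theorem}

Our main result gives diagonal surfaces of Picard rank $1$ on which the Brauer--Manin obstruction is the \emph{only} obstruction. For $a,d\in\Q^*$, let $X_{d,a}\subset\PP_\Q(1,1,2,3)$ be the surface
\begin{equation}\label{E:X}
dw^2=2z^3+a^2x^6+a^{-2}y^6 .
\end{equation}
It is isomorphic to $w^2=z^3+Ax^6+By^6$ with $A=4d^3a^2$ and $B=4d^3a^{-2}$.

\begin{theorem}\label{T:main}
Let $d\equiv73$ or $97\bmod120$ be a squarefree integer. Let $T=\emptyset$; if $79\mid d$, we also allow $T=\{79\}$. There is a constant $N=N(d)$ with the following property. Suppose that $a\in\Q^*$ satisfies:
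\begin{enumerate}
\item[(a)] $a$ is a cube in $\Q_p$ for $p\in\{2,3\}\cup T$, and $3\nmid v_p(a)$ for all other primes $p\le N$;
\item[(b)] $v_p(a)\equiv2\bmod3$ for all $p\mid d$ with $p\notin T$, and the elliptic curve $dw^2=2z^3+a^2$ has a rational point $Q$ whose multiples are dense in its $\Q_p$-points for each of these $p$.
\end{enumerate}
Then $X=X_{d,a}$ has Picard rank $1$, and $\overline{X(\Q)}=X(\Aff_\Q)^{\Br}$. More precisely:
\begin{enumerate}
\item If $T=\emptyset$, then $X$ satisfies weak approximation.
\item If $T=\{79\}$, then $X$ fails weak approximation. An adelic point lies in $\overline{X(\Q)}$ if and only if its $79$-adic component satisfies $|z^3|>\max(|a^2x^6|,|a^{-2}y^6|)$.
\end{enumerate}
For each $d$ and $T$, infinitely many pairwise nonisomorphic surfaces satisfy \textup{(a)} and \textup{(b)}.
\end{theorem}

For example, one may take $d=-23$ in~(1) and $d=-17\cdot79$ in~(2). Both theorems are unconditional. We have not computed $N$. We do not prove~\eqref{E:conj} for the surfaces of Theorem~\ref{T:twists}: our argument does not handle small primes of good reduction, and condition~(a) is there to exclude them.

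To prove Theorem~\ref{T:main} we construct a threefold $W$ that is fibred in conics over $X$ and also has a fibration in curves of genus $1$. Multiplication on these curves, and on the anticanonical curves of $X$, produces new rational points from old ones. Near a degenerate curve of genus $1$, a suitable large multiplier moves a point a long way at one prime and hardly at all at the others. This reduces the theorem to local questions, which we answer at every prime.

Several ingredients have precedents. The plan of proving weak approximation by spreading rational points and then working prime by prime is Swinnerton-Dyer's~\cite{SD01,SD13}. Multiplication maps on genus $1$ fibrations are used to produce rational points in~\cite{BT,vL}, and procyclic groups at primes of additive reduction are used in~\cite{Pan}. At large primes we use maps with irreducible fibres, as in~\cite{DS,DSW1}. Dominating a surface of degree $1$ by a torsor under its elliptic fibration is the method of~\cite{CLOP}, where the idea is attributed to Dolgachev and Gross.

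Background material is collected in \S\ref{S:background}. We construct $W$ in \S\ref{S:curves} and use it to move rational points in \S\ref{S:moves}. Large primes of good reduction are the subject of \S\ref{S:good}, and \S\ref{S:local} contains the remaining local computations. Both theorems are proved in \S\ref{S:proofs}.

\subsection{Notation}
Except in \S\ref{S:background} and \S\ref{S:twists}, $X$ is the surface~\eqref{E:X} and $b=1/a$. When a prime $p$ is fixed, we write $K=\Q_p$, and $v$ and $|\cdot|$ denote the valuation and absolute value on $\C_p$, with $v(p)=1$. The $p$-adic component of $\gamma\in\Zhat$ is $\gamma_p$.

\section{Background}\label{S:background}

\subsection{The anticanonical pencil}
Let $X$ be a diagonal del Pezzo surface of degree $1$, let $O$ be the point $x=y=0$, and put $t=x/y$. The anticanonical curves $X_t$, for $t\in\PP^1$, are integral. All but six are elliptic curves with origin $O$. We call a point \defi{ordinary} if it is different from $O$ and lies on a smooth $X_t$. The Bertini involution $w\mapsto-w$ is the map $P\mapsto-P$. It acts as $-1$ on the orthogonal complement of the canonical class in $\Pic X_\Qbar$.

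\begin{lemma}\label{L:rank}
If neither $d$ nor $-3d$ is a square, then $X_{d,a}$ and the surface of Theorem~\ref{T:twists} have Picard rank $1$.
\end{lemma}

\begin{proof}
Each is the twist of the surface with $d=1$ by $\Q(\sqrt d)$, through the Bertini involution. By~\cite[Proposition~5.1]{VA}, the exceptional curves of the untwisted surface are defined over $\Q(\sqrt{-3},\sqrt[3]2,\sqrt[3]a)$. This field does not contain $\sqrt d$. Hence some Galois element acts on the Picard group of the twist as the Bertini involution.
\end{proof}

\subsection{Quaternion algebras}
If the divisor of $h\in\Q(X)^*$ is a norm from $\Q(\sqrt d)$, then $(d,h)\in\Br X$; see~\cite[Proposition~3.1]{VA}. A class that vanishes at $O$ obstructs weak approximation as soon as it is nonzero at one local point.

\subsection{Jacobi's functions}\label{S:jacobi}
For $\lambda\ne0,1$, consider the projective curve
\[
\sn^2+\cn^2=1,\qquad\lambda\sn^2+\dn^2=1,
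\]
with origin $(\sn,\cn,\dn)=(0,1,1)$. It is an elliptic curve with Legendre parameter $\lambda$. The hyperplane section $\sn=0$ is its $2$-torsion subgroup, so it is linearly equivalent to four times the origin.

The classical parametrization by theta functions~\cite[Chapters XXI--XXII]{WW} rests on identities of formal series. As in Tate's theory~\cite[V.3]{Sil}, it therefore holds over $\C_p$. For small $\lambda\in\C_p^*$ we obtain a parameter $q$, with $\lambda=16q(1+O(q))$, and an analytic homomorphism $\xi\mapsto(\sn,\cn,\dn)$ from $\C_p^*$ to the curve. It has the following properties.
\begin{enumerate}
\item[(J1)] Replacing $\xi$ by $q\xi$ changes the signs of $\cn$ and $\dn$ and preserves $\sn$.
\item[(J2)] As $q\to0$ we have $\cn+\sqrt{-1}\sn\to\xi$ and $\dn\to1$, uniformly for fixed $|\xi|$.
\end{enumerate}

\section{Curves of genus 1 on diagonal surfaces}\label{S:curves}

In this section the ground field has characteristic $0$.

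\subsection{A conic bundle}
Put
\[
f=u^4+2au,\qquad g=2bu^3+1,\qquad F=f(u)x^2+g(u)y^2,\qquad\phi=f/g .
\]
We regard $g$ as a quartic with a root at $\infty$, so that $fg$ has eight distinct roots. Since
\[
\phi'=2b(u^3-a)^2/g^2,
\]
the map $\phi$ has three branch points. They form a $\mu_3$-orbit and have ramification type $(3,1)$, so the geometric monodromy group of $\phi$ is $A_4$.

Let $Y$ be the double cover $dr^2=F$ of $\PP^1_t\times\PP^1_u$, and let $R\mapsto\bar R$ be the involution $r\mapsto-r$. The surface $Y$ is smooth. Its fibres $C_u$ over $\PP^1_u$ are conics, which degenerate into two distinct lines at the roots of $fg$. Its fibres $Y_t$ over $\PP^1_t$ are integral of arithmetic genus $1$, and $Y_t$ is smooth exactly when $X_t$ is.

Consider the symmetric bilinear form
\[
M=\begin{pmatrix}x^2&by^2&-z\\ by^2&2z&ax^2\\ -z&ax^2&y^2\end{pmatrix}.
\]
The equation of $X$ is $\det M=-dw^2$. Also $M(\nu,\nu)=F$ for $\nu=\nu(u)=(u^2,u,1)$.

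Let $R_1=(u_1,r_1)$ and $R_2=(u_2,r_2)$ be points of $Y_t$ with $u_1\ne u_2$, and put $\nu_k=\nu(u_k)$. The condition $M(\nu_1,\nu_2)=dr_1r_2$ determines
\begin{equation}\label{E:sum}
z=\frac{x^2\bigl(u_1^2u_2^2+a(u_1+u_2)\bigr)+y^2\bigl(1+bu_1u_2(u_1+u_2)\bigr)-dr_1r_2}{(u_1-u_2)^2}.
\end{equation}
With $\epsilon=(1,0,0)$, set $w=\bigl(r_1M(\nu_2,\epsilon)-r_2M(\nu_1,\epsilon)\bigr)/(u_1-u_2)$. Computing $\det M$ in the basis $\nu_1,\nu_2,\epsilon$ gives $\det M=-dw^2$. We obtain a point $\pi(R_1,R_2)\in X_t$ that is symmetric in $R_1$ and $R_2$.

This is the classical map to the Jacobian of a quartic; cf.~\cite{Weil}. Indeed, for general $R_2$ the only pole of~\eqref{E:sum} as a function of $R_1$ is a double pole at $\bar R_2$. So for smooth $Y_t$, the map $R_1\mapsto\pi(R_1,R_2)$ is an isomorphism taking $\bar R_2$ to $O$. By rigidity, there is an identification of $X_t$ with the Jacobian of $Y_t$ under which
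\begin{equation}\label{E:jac}
\pi(R_1,R_2)=[R_1+R_2-h],
\end{equation}
where $h$ is a fibre of $u$. In particular, $\pi$ extends to all pairs of points on smooth fibres.

We need two special cases. For $\pi(R,R)$, the form $M$ is degenerate on the plane spanned by $\nu(u)$ and its derivative. This gives
\begin{equation}\label{E:double}
2z=\frac{(\partial F/\partial u)^2}{4dr^2}-4u(ux^2+by^2).
\end{equation}
If $d=1$, then $Y\to\PP^1_t$ has the section $e$ given by $(u,r)=(0,y)$. For $\pi(e,R)$ we get
\begin{equation}\label{E:eR}
z=(aux^2+y^2-yr)/u^2 .
\end{equation}
Eliminating $r$ gives
\begin{equation}\label{E:quadratic}
(z^2-x^2y^2)u^2-2(ax^2z+by^4)u+(a^2x^4-2y^2z)=0,
\end{equation}
whose discriminant is $4y^2w^2$. If $P\in X$ has $y\neq0$, then every nonzero root $u$ gives a point $R\in C_u$ with $P=\pm\pi(e,R)$. On the fibre $y=0$, the point $e$ is rational for every $d$, and $\pi(e,R)$ has $z=ax^2/u$.

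Up to rescaling the coordinates, these constructions depend only on $a$ modulo cubes and on $d$ modulo squares. Up to the sign of $w$, they are preserved by the exchange $(x,a,u)\leftrightarrow(y,b,1/u)$. So every statement below has a \defi{mirror image}.

\subsection{The threefold}
Let $\calB\subset\Sym^2\PP^1_u=\PP^2$ be the open set of pairs $\{u_1,u_2\}$ for which $0,\infty,\phi(u_1),\phi(u_2)$ are distinct. Let $W\to\calB$ be the smooth proper family of curves of genus $1$
\[
E\colon\quad dr_1^2=f(u_1)x^2+g(u_1)y^2,\qquad dr_2^2=f(u_2)x^2+g(u_2)y^2
\]
in $\PP^3$. The Legendre parameter of $E$ is $\phi(u_1)/\phi(u_2)$. Formula~\eqref{E:sum} defines a morphism $\pi\colon W\to X\setminus\{O\}$.

Let $H$ be the hyperplane class of $E$. For $n\equiv1\bmod4$ and $\rho\in E$, put
\[
[n]\rho=\rho+\tfrac{n-1}4(4\rho-H).
\]
This is a finite \'etale map $W\to W$ over $\calB$. If a point where one of the four coordinates vanishes is taken as the origin of $E$, then $[n]$ is multiplication by $n$.

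\begin{proposition}\label{P:W}\hfill
\begin{enumerate}
\item The morphism $\pi\colon W\to X\setminus\{O\}$ is smooth and surjective. Its geometric fibres are irreducible rational curves, and the modular invariant of $E$ is nonconstant on each of them.
\item Each curve $\pi(E)$ is ample, and only finitely many $E$ have a given image.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At any point of $W$ one of the $r_k$ is nonzero, say $r_2$. Keep $u_2$ fixed. Then $R_2$ is a section of $Y$ over an \'etale neighbourhood in $\PP^1_t$. Over this neighbourhood, $R_1\mapsto\pi(R_1,R_2)$ is a birational map from $Y$ to the blow-up of $X$ at $O$. Both are relatively minimal genus $1$ fibrations, so the map is an isomorphism. Hence $\pi$ is smooth.

Let $P\ne O$. The form $M$ has rank at least $2$ at $P$, because $X$ is smooth. Identify $\{u_1,u_2\}$ with the plane spanned by $\nu_1$ and $\nu_2$. Let $\Gamma\subset\PP^2$ be the set of planes on which $M$ is degenerate. If $w\ne0$, then $\Gamma$ is the dual conic of $M$, and $\pi^{-1}(P)\cong\Gamma\cap\calB$. If $w=0$, then $\Gamma$ is the line of planes containing $\ker M$. In that case $\pi^{-1}(P)$ is the part above $\calB$ of a double cover of $\Gamma$ with two branch points. It remains to show that $\phi(u_1)/\phi(u_2)$ is not equal to a constant $\mu$ along $\Gamma$.

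If $\mu\in\{0,\infty\}$, then $\Gamma$ is a line $u_1=u_0$, where $u_0$ is a root of $fg$. Then $\nu(u_0)\in\ker M$, so $u_0$ is a multiple root of $F$. This forces $u_0^3=a$, a contradiction.

Otherwise, consider the curve $\phi(u_1)=\mu\phi(u_2)$, of bidegree $(4,4)$. If $\mu^3\ne1$ it is irreducible, because $\phi$ and $\mu\phi$ have disjoint branch loci. If $\mu^3=1$ it is the union of $u_1=\mu u_2$ and an irreducible curve of bidegree $(3,3)$, because $\phi(\mu u)=\mu\phi(u)$ and $A_4$ is doubly transitive. Since $\deg\Gamma\le2$, the only possibility is that $\Gamma$ is the conic $u_1=\mu u_2$. Then $M$ is antidiagonal, so $x=y=0$. This is again a contradiction.

(2) The curve $\pi(E)$ is stable under the Bertini involution, so its class is a positive multiple of the anticanonical class. It is not the curve $w=0$, which has genus $4$. Hence the conic defined by $M$ is generically smooth along $\pi(E)$, and it varies. Two distinct smooth conics have at most four common tangents, so at most four curves $E$ share an image.
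\end{proof}

\section{Moving rational points}\label{S:moves}

Fix a finite set $S$ of primes, and put $\calP=\pi(W(\Q))$. Let $Z$ be the set of points of $\prod_{p\in S}X(\Q_p)$ all of whose neighbourhoods contain a subset of $\calP$ that is Zariski dense in $X$. The set $Z$ is closed.

The $\Q_p$-points of an elliptic curve form a profinite group. So $\gamma P$ makes sense for $\gamma\in\Zhat$, and $[\gamma]\rho$ makes sense for $\gamma\in1+4\Zhat$.

\begin{lemma}\label{L:moves}
Let $(P_p)\in Z$.
\begin{enumerate}
\item If all the $P_p$ are ordinary and $\gamma\in\Zhat$, then $(\gamma P_p)\in Z$.
\item If $\rho_p\in W(\Q_p)$ lies above $P_p$ for each $p$, and $\gamma\in1+4\Zhat$, then $(\pi([\gamma]\rho_p))\in Z$.
\end{enumerate}
Moreover, there is a dense open $U_0\subset X$ such that $\calP\cap U_0\subset Z$.
\end{lemma}

We call (1) a \defi{fibre move} and (2) a \defi{curve move}, with \defi{multiplier} $\gamma$.

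\begin{proof}
Since $Z$ is closed, we may take $\gamma$ to be a nonzero integer $n$.

(1) By~\eqref{E:jac}, the points of $\calP\cup\{O\}$ on a smooth fibre are the classes of $\Q$-rational divisors of degree $0$ on $Y_t$. They form a group. Multiplication by $n$ is a dominant rational self-map of $X$, defined at all ordinary points.

(2) As $\pi$ is smooth, a point $P\in\calP$ near $(P_p)$ has local lifts near the $\rho_p$. The curve $\pi^{-1}(P)$ is an open subset of $\PP^1_\Q$, so it has infinitely many rational points near these lifts. The resulting points are Zariski dense in $W$. Now apply the dominant morphism $\pi\circ[n]$.

For the last claim, use Mazur's theorem~\cite{Maz}. The points $\rho\in W(\Q)$ for which $4\rho-H$ is torsion lie on a surface in $W$. Choose $U_0$ so that no fibre of $\pi$ over $U_0$ lies in this surface. A point $P\in\calP\cap U_0$ then has infinitely many rational lifts $\rho$ with $4\rho-H$ of infinite order. For each of them, the points $\pi([n]\rho)$ with $n$ close to $1$ in $\Zhat$ are close to $P$ and Zariski dense in $\pi(E)$. Conclude by Proposition~\ref{P:W}(2).
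\end{proof}

These moves act at all primes at once. The next one acts at a single prime $p\in S$.

\begin{definition}\label{D:kinds}
Let $u\in K$ with $f(u)g(u)\ne0$. The conic $C_u$ is of the \defi{first kind} if $-f(u)g(u)\in K^{*2}$ and $\phi'(u)\neq0$. For $R\in C_u$ we then put
\[
\kappa(R)=\pi(R,R),\qquad\xi(R)=\frac{\sqrt f\,x+\sqrt{-g}\,y}{\sqrt d\,r}.
\]
Suppose that $d\in K^{*2}$, and rescale so that $d=1$. The conic is of the \defi{second kind} if $f(u)\in K^{*2}$. We then put
\[
\kappa(R)=\pi(e,R),\qquad\xi(R)=\frac{r+\sqrt f\,x}{\sqrt g\,y}.
\]
\end{definition}

In both cases $\xi$ is a coordinate on $C_u$. Its finite nonzero values on $C_u(K)$ lie in a single coset $\sqrt c\,K^*$ with $c\in K^*$.

\begin{proposition}\label{P:conic}
Let $(P_{p'})_{p'\in S}\in Z$, and let $C_u$ be a conic of either kind over $K=\Q_p$. Suppose that $P_p$ is ordinary and that $P_p=\pm\kappa(R)$, where $R\in C_u(K)$ and $|\xi(R)|\ne1$. The values $\xi(R)=0,\infty$ are allowed. Then the tuple remains in $Z$ when $P_p$ is replaced by $\kappa(R')$ or $-\kappa(R')$, for any $R'\in C_u(K)$.
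\end{proposition}

We call this replacement, or its mirror image, a \defi{conic move}.

\begin{proof}
The formula for $\kappa$ defines a map from $Y$ to $X$ that is \'etale at $R$, and the hypotheses are open conditions. Also $Z$ is closed. After moving $u$, $R$ and $R'$ slightly, we may therefore assume that the tuple is a rational point $P\in\calP\cap U_0$. We may also assume that $R'$ lies on a smooth $Y_t$, and that $\xi=\xi(R)$ and $\xi'=\xi(R')$ are finite and nonzero. Choose the square roots so that $|\xi|<1$. By the symmetry $r\mapsto-r$, we may take $P=\kappa(R)$.

Let $n=1+m!$ with $m\to\infty$. Then $\xi^n/\xi'$ lies in $K^*$ and tends to $0$. At the primes $p'\ne p$, fix any lift $\rho\in W(\Q)$ of $P$, so that $[n]\rho\to\rho$. At $p$ we choose a lift $\rho_n=\{R_1,R_2\}$ that depends on $n$. Write $f_k=f(u_k)$ and $g_k=g(u_k)$, choose all square roots by continuity, and write $\alpha\sim\beta$ if $\alpha/\beta\to1$.

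\emph{First kind.} Let $R_1,R_2=R\pm\exp(\sqrt s)$, where $s\in K^*$ is small and $\exp$ is the exponential of $X_t$. This pair is defined over $K$, and $\pi(R_1,R_2)=P$. We put the curve $E$ in the form of \S\ref{S:jacobi} by setting
\[
\sn=\frac{\sqrt{g_2}\,y}{\sqrt d\,r_2},\qquad\cn=\frac{\sqrt{f_2}\,x}{\sqrt d\,r_2},\qquad\dn=\sqrt{\frac{f_2}{f_1}}\,\frac{r_1}{r_2},\qquad\lambda=1-\frac{\phi(u_2)}{\phi(u_1)}.
\]
As $r\ne0$ and $\phi'(u)\ne0$, we have $q^2\sim cs$ for a constant $c\in K^*$. Choose $s$ so that $q^2\sim\xi^n/\xi'$.

\emph{Second kind.} Let $R_1\in Y_t(K)$ be the point near $e$ with a given small coordinate $u_1\in K^*$. Define $R_2$ by $\pi(R_1,R_2)=P$. This time we set
\[
\sn=\frac{\sqrt{-f_2}\,x}{\sqrt{g_2}\,y},\qquad\cn=\frac{r_2}{\sqrt{g_2}\,y},\qquad\dn=\frac{r_1}{\sqrt{g_1}\,y},\qquad\lambda=\frac{\phi(u_1)}{\phi(u_2)}.
\]
Here $q\sim cu_1$ for a constant $c\in K^*$. Choose $u_1$ so that $q\sim\xi^n/\xi'$.

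In both cases $\cn+\sqrt{-1}\sn\to\xi$ and $\dn\to1$ at $\rho_n$. These two functions determine a point of $E$. By (J2) and Hensel's lemma, $\rho_n$ has a parameter $\xi_n\sim\xi$. The absolute value is nonarchimedean, so the parameter of $[n]\rho_n$ is $\xi_n^n\sim\xi^n$. This is $\sim q^2\xi'$ for the first kind, and $\sim q\xi'$ for the second. By (J1) and (J2), the pair $[n]\rho_n$ tends to $\{R',R'\}$ or to $\{\bar e,\bar R'\}$, respectively.

By Lemma~\ref{L:moves}(2), we may therefore replace $P_p$ by $\kappa(R')$ for the first kind, and by $-\kappa(R')$ for the second. To get the other sign, use $-\kappa(R')=\kappa(\bar R')$ for the first kind, and apply the result twice for the second.
\end{proof}

\section{Large primes of good reduction}\label{S:good}

Fix $d$ as in Theorem~\ref{T:main}. Let $p\ge5$, and suppose that $a$ and $d$ are $p$-adic units. Over an unramified extension of $\Z_p$, the constructions of \S\ref{S:curves} become isomorphic to those for $a=d=1$. The isomorphism is given by a choice of $\sqrt[3]a$ and $\sqrt d$, so it is well defined up to $\mu_3\times\mu_2$. For this reason, the lower bounds on $p$ in this section \emph{do not depend on $a$}.

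Write $\pi_\ell=\pi\circ[\ell]$.

\begin{lemma}\label{L:monodromy}
In characteristic $0$, the following holds for all large primes $\ell\equiv1\bmod4$. Each geometric fibre $\pi_\ell^{-1}(P)$ is either irreducible, or the union of an irreducible curve and a section over $\pi^{-1}(P)$. The geometric generic fibre is irreducible.
\end{lemma}

\begin{proof}
The cover $\pi_\ell^{-1}(P)\to\pi^{-1}(P)$ is a torsor under the $\ell$-torsion of the Jacobian of $E$. The modular invariant is a nonconstant function of bounded degree on the rational curve $\pi^{-1}(P)$. For large $\ell$, a pole of it gives an element of order $\ell$ in the monodromy of the $\ell$-torsion. There is no invariant line, since the modular curve $X_0(\ell)$ has positive genus. So this monodromy group is $\SL_2(\F_\ell)$.

The affine monodromy group of the torsor either contains all translations, or is isomorphic to $\SL_2(\F_\ell)$. In the second case it fixes the unique fixed point of its central involution, and it is transitive on the other points. For generic $P$ this case is impossible. The section would be defined over the function field of $X$, whereas $W$ is irreducible.
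\end{proof}

\begin{proposition}\label{P:good}
There are distinct primes $\ell_1,\ell_2\equiv1\bmod4$, modulo which $d$ is not a square, with the following property. Let $p$ be large and $a\in\Z_p^*$. Let $P\in X(\Q_p)$ be a point that does not reduce to $O$. Then there are $\rho_1,\rho_2\in W(\Q_p)$ and a $\Q_p$-point $R$ on a conic of the first kind such that
\[
\pi(\rho_1)=\pi(R,R),\qquad\pi(\rho_2)=\pi_{\ell_1}(\rho_1),\qquad P=\pi_{\ell_2}(\rho_2).
\]
\end{proposition}

\begin{proof}
We work first over $\Qbar$, with $a=d=1$. Take the open subset of $Y$ where $u$ is finite, $rfg\phi'\ne0$ and $Y_t$ is smooth. Let $Y'$ be its double cover $\delta^2=-f(u)g(u)$. Then $Y'$ is irreducible, and $R\mapsto\pi(R,R)$ is an \'etale map $Y'\to X$. By Proposition~\ref{P:W}, the threefold $V_1=Y'\times_XW$ is irreducible. It is \'etale over $W$.

We claim that for large $\ell_1$, the smooth map $V_1\to X$ induced by $\pi_{\ell_1}$ has geometrically irreducible generic fibre. Let $L$ be the Galois closure of $\Qbar(V_1)/\Qbar(W)$, and let $\Delta\subset W$ be its branch divisor. Neither depends on $\ell_1$. Put $k=\pi_{\ell_1}^*\Qbar(X)$, and let $k'$ be the algebraic closure of $k$ in $L$. By Lemma~\ref{L:monodromy} we have $k'\cap\Qbar(W)=k$, so $k'/k$ is Galois.

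Let $D\subset X$ be an irreducible curve. By Proposition~\ref{P:W}(2), the divisor $\pi_{\ell_1}^{-1}(D)$ meets a general $E$ in at least $\ell_1^2$ points. Take $\ell_1^2$ larger than the number of points in which $\Delta$ meets a general $E$. Then some component of $\pi_{\ell_1}^{-1}(D)$ is not in $\Delta$. Since $\pi_{\ell_1}$ is smooth, $k'/k$ is unramified at one place above $D$, and hence at all of them. As $X$ is simply connected, purity gives $k'=k$. This proves the claim.

Choose a dense open $U\subset X$, defined over $\Q$ and stable under $\mu_3\times\mu_2$, over which the fibres of $V_1$ are nonempty and geometrically irreducible. Put $V_2=\pi^{-1}(U)$. For some constant $c$, all but finitely many curves $E$ have at most $c$ points outside $V_2$. Take $\ell_2$ large, with $\ell_2^2-1>c$. For every $P\ne O$, the curve $\pi_{\ell_2}^{-1}(P)$ has a unique component of degree at least $\ell_2^2-1$ over $\pi^{-1}(P)$. This component meets $V_2$.

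These properties of the fibres are constructible, so they hold modulo all large primes, as does the smoothness of the maps. Being unique, the distinguished component is Galois-stable, also after twisting. All the curves involved have bounded genus and a bounded number of points at infinity. For large $p$, the Weil bound and Hensel's lemma therefore lift $P$ to $\rho_2\in V_2(\Z_p)$, and then lift $\pi(\rho_2)$ to $V_1(\Z_p)$.
\end{proof}

For odd $n$ and a point $R$ on a smooth $Y_t$, put $n*R=R+\frac{n-1}2\pi(R,R)$. Then $\pi(n*R,n*R)=n\,\pi(R,R)$.

\begin{lemma}\label{L:split}
There is an integer $n_0$ prime to $2d$ with the following property. Let $p$ be large and $a\in\Z_p^*$. Let $\Gamma$ be a geometrically irreducible component, defined over $\F_p$, of a fibre of $Y_{\F_p}\to\PP^1_u$. Then there is a point $R\in\Gamma(\F_p)$, smooth on that fibre and lying on a smooth $Y_t$, such that at $n*R$ the coordinate $u$ is finite, $\phi'\ne0$, and $-fg$ is a nonzero square.
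\end{lemma}

\begin{proof}
Let $R$ be the generic point of $\Gamma$. The map $\Gamma\to\PP^1_t$ has degree $1$ or $2$. The singular fibres of the pull-back of the elliptic fibration have type II, except for at most two of type IV when the degree is $2$. By Shioda's height formula~\cite[Theorem~8.6]{Shi}, the nonzero section $\pi(R,R)$ has height at least $2$.

If $u$ is constant at $n*R$, then~\eqref{E:double} or its mirror image bounds the height of $n\,\pi(R,R)$ by an absolute constant. So for a fixed large $n_0$, the function $u(n_0*R)$ on $\Gamma\cong\PP^1$ is nonconstant and of bounded degree. The curve $\delta^2=-fg$ has genus $3$. Hence the value of $-fg$ at this function is not a constant times a square. The Weil bound finishes the proof.
\end{proof}

We now fix $N\ge\max(|d|,\ell_1,\ell_2)$ such that Proposition~\ref{P:good} and Lemma~\ref{L:split} hold for $p>N$.

\section{Local points}\label{S:local}

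Let $a$ satisfy (a) and the congruences in (b). For a point of $X(K)$ with $z\ne0$, put
\[
i=v(x)+\tfrac13v(a)-\tfrac12v(z),\qquad j=v(y)-\tfrac13v(a)-\tfrac12v(z).
\]
We call $(i,j)$ the \defi{type} of the point. Let $D_p\subset X(K)$ be the set of points with $i,j>0$. It is the open and closed neighbourhood of $O$ given by $|z^3|>\max(|a^2x^6|,|b^2y^6|)$.

At $2$ and $3$ we rescale so that $a=d=1$. At the other primes we rescale so that $v(a)\in\{0,1,2\}$, and so that $a=1$ if $p\in T$. For odd $p$ we have $v(z)\equiv v(d)\bmod2$ on $D_p$. The finite types in $D_p$ are therefore obtained from a smallest one by adding nonnegative integers. The table gives the smallest type and names the classes of odd primes.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
prime & condition & smallest type\\
\hline
$3$ & & $(1,1)$\\
\defi{good} & $p>N$, $v(a)=0$ & $(1,1)$\\
\defi{cubic} & $p\nmid d$, $v(a)\ne0$ & $(1/3,2/3)$ or $(2/3,1/3)$\\
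\defi{sextic} & $p\mid d$, $v(a)=2$ & $(1/6,5/6)$\\
$79$ & $79\in T$ & $(1/2,1/2)$\\
\hline
\end{tabular}
\end{center}

\subsection{Points near the anticanonical point}

\begin{lemma}\label{L:fibre}
If $X_t$ is smooth, then $D_p\cap X_t$ is a subgroup isomorphic to $\Z_p$. Multiplication by $\gamma$ adds $(v(\gamma_p),v(\gamma_p))$ to the type.
\end{lemma}

\begin{proof}
Let $p$ be odd. Over $\C_p$, rescale so that $a=d=1$ and $2z=1$. Then $v(x)=i$, $v(y)=j$ and $4w^2=1+\eta$, where $\eta=4(x^6+y^6)$. If $s$ is a linear coordinate on the line $x=ty$, then $ds/w$ is an invariant differential on $X_t$. The formal logarithm is thus
\[
s\Bigl(1+\sum_{k\ge1}\binom{-1/2}k\frac{\eta^k}{6k+1}\Bigr).
\]
We have $v(\eta)\ge1$, so $v(\eta^k)>v(6k+1)$ except when $p=7$, $k=1$ and $v(\eta)=1$. Apart from this exception, the logarithm is an isometry and the lemma follows.

In the exceptional case $7$ is sextic and $i=1/6$. The group is a pro-$7$ extension of $\Z/7\Z$ by $\Z_7$. Its logarithm preserves valuations if $v(1-\eta/14)=0$, and otherwise the group has $7$-torsion. The class of $\eta/7$ modulo $7$ is the same for all points with $i=1/6$, since units satisfy $x^6\equiv1\bmod7$. In the original coordinates with $z=d/2$ we have $\eta\equiv4a^2x^6/d^3\bmod49$. So we only need to exclude
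\begin{equation}\label{E:seven}
4a^2/d^3\equiv14\bmod49 .
\end{equation}
This congruence fails whenever (b) holds, since $X_\infty(\Q_7)$ is then procyclic. When $7\mid d$, we include its failure in the standing assumptions of this section.

Finally let $p=2$, and take $(x,y)$ primitive. Then $D_2\cap X_t$ is the group of points with nonsingular reduction on $(2w)^2=(2z)^3+4(x^6+y^6)$. It is filtered by $v(z)=-1,-3,\dots$, with quotients of order $2$. The duplication formula
\begin{equation}\label{E:dup}
z(2P)=9z^4/(2w^2)-2z
\end{equation}
shows that doubling lowers $v(z)$ by exactly $2$.
\end{proof}

The next lemma changes $i$ without changing $j$.

\begin{lemma}\label{L:scale}
Let $p$ be odd. Let $P\in D_p$ have $y\ne0$ and type $(i,j)$, where $i\ge j$ or $2i-j\ge1$. Then $P$ has a lift $\rho\in W(K)$ such that:
\begin{enumerate}
\item $[\gamma]\rho$ depends only on $\gamma_p$;
\item $\pi([\gamma]\rho)$ has type $(i+v(\gamma_p),j)$;
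\item as $\gamma$ varies, the coordinate $t$ of $[\gamma]\rho$ takes every value in $t(P)\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The table shows that $2i-j\ge1$, except for the type $(1/2,1/2)$ at $79$. Rescale over $\C_p$ so that $a=d=1$ and $2z=1$. The form $M$ is degenerate on the span of $\nu(u)$ and $\nu(-u)$ when
\[
(x^2-y^4)u^4-(1+2x^2y^2)u^2+(y^2-x^4)=0.
\]
Exactly one root $u^2$ has positive valuation, and it has $v(u)=j$. By uniqueness, the pair $\{u,-u\}$ is defined over $K$ in the original coordinates. Since $w\ne0$, so is the corresponding lift $\rho$. From $\phi(u)=2u+O(u^4)$ we see that $\phi_\pm=\phi(\pm u)$ have valuation $j$ and that $v(\phi_++\phi_-)\ge4j$. In particular the pair lies in $\calB$.

The curve $E$ is $c_\pm^2=1+\phi_\pm t^2$, where $c_\pm=r_\pm/(y\sqrt{g(\pm u)})$. On the disc $v(t)\ge i-j$ we have $v(\phi_\pm t^2)\ge2i-j>0$. So $E$ splits into four sheets over this disc. Choose the square roots so that $c_\pm\equiv1$ on the sheet $G$ containing $\rho$. By the addition formulas for Jacobi's functions, $G$ is a subgroup with origin at $t=0$. It is Galois-stable because it contains $\rho$.

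The logarithm of $G$ is
\[
\int\frac{dt}{c_+c_-}=t\Bigl(1+\sum_{k\ge1}\frac{\alpha_kt^{2k}}{2k+1}\Bigr),\qquad v(\alpha_kt^{2k})\ge k(2i-j),\quad v(\alpha_1t^2)\ge2i+2j .
\]
Every term of the sum has positive valuation; the last estimate is needed only for $p=3$. Hence the logarithm is an isometry of the disc. This proves (1) and (3), and shows that $[\gamma]$ adds $v(\gamma_p)$ to $v(t)$.

It remains to see that $j$ is constant on $G$. By~\eqref{E:sum},
\[
z/y^2=(1+u^4t^2-r_+r_-/y^2)/(4u^2).
\]
The residue of the numerator is constant on $G$. It is nonzero at $\rho$, where $v(z/y^2)=-2j$.
\end{proof}

Using Lemma~\ref{L:scale} or its mirror image to adjust $t$, and then Lemma~\ref{L:fibre}, we get the following.

\begin{corollary}\label{C:type}
Let $p$ be odd. A point of $D_p$ with $xy\ne0$ can be taken to any ordinary point of the same type by a curve move and a fibre move. Their multipliers can be chosen to be units at $p$ and to equal $1$ at all other primes. \qed
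\end{corollary}

Call a finite type \defi{central} if $|i-j|<1$.

\begin{lemma}\label{L:central}
Let $p\ge5$. Each central type other than $(1/6,5/6)$ is the type of some $\kappa(R)$, where $R$ is a $K$-point on a conic of the first kind. Every conic of the first kind has $K$-points $R$ with $xy\ne0$ and $|\xi(R)|\ne1$ such that $\kappa(R)$ is ordinary and arbitrarily close to $O$.
\end{lemma}

\begin{proof}
A conic of the first kind has two $K$-points with $r=0$. At these, $xy\ne0$ and $\partial F/\partial u\ne0$. By~\eqref{E:double}, nearby points satisfy the second assertion.

Suppose that $p$ is good or $p\in T$. Choose $u\in\Z_p$ such that $-fg$ is a unit square and $u^3-a$ is a unit. At good primes this is possible by Lemma~\ref{L:split}. At $79$ take $u=2$, for which $-fg\equiv23^2$. By Hensel's lemma, $C_u$ has points with $x$ and $y$ units and with any prescribed $r\ne0$ such that $v(dr^2)>0$. Then~\eqref{E:double} gives $v(z)=-v(dr^2)$. This yields all types $(i,i)$.

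Suppose that $v(a)\in\{1,2\}$. Take $u=-2a$, so that $-fg=4a^2(1-4a^2)(1-16a^2)$ is a square. With $x=1$, $y=2ay_0$ and $r=2ar_0$, the conic is
\[
dr_0^2=(1-16a^2)y_0^2-(1-4a^2).
\]
It has points with $y_0$ a unit and $v(r_0)=k$, for every $k\ge0$. This is clear when $v(dr_0^2)>0$. Otherwise we need a point of $y_0^2-dr_0^2=1$ over $\F_p$ with both coordinates nonzero. That curve has $p-\bigl(\frac dp\bigr)\ge6$ points, since $d$ is not a square modulo $5$, and at most four of them have a zero coordinate.

Now~\eqref{E:double} gives $v(z)=-v(dr_0^2)$. So the type is
\[
\bigl(\tfrac13v(a)+\tfrac12v(d)+k,\ \tfrac23v(a)+\tfrac12v(d)+k\bigr).
\]
The mirror image of this construction, in which $v(a)$ is replaced by $3-v(a)$, gives the central types with $i>j$. Only $(1/6,5/6)$ is missed.
\end{proof}

\subsection{The remaining points}

\begin{lemma}\label{L:outside}
Let $p$ be $2$, $3$, cubic or sextic. Consider a fibre with $|by^3|<|ax^3|$, and scale so that $x=1$.
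\begin{enumerate}
\item If $d\notin K^{*2}$, then $X_t(K)\subset D_p$.
\item If $d=1$, then the points outside $D_p$ are those with $|z|<|a|^{2/3}$, and
\[
X_t(K)=(D_p\cap X_t)\times\Z/3\Z .
\]
The second factor is generated by a point with $z=0$. For $p=2$, the topological generators of $X_t(K)$ are the points with $v(z)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point outside $D_p$ has $|z|\le|a|^{2/3}$. Equality is impossible: for $p\ge5$ because $3\nmid v(a)$, and for $p=2,3$ by reduction modulo $8$ and $9$. Therefore $dw^2/a^2$ is a nonzero square. This proves (1).

Let $d=1$, and let $\tau=(0,c)$ be a point of order $3$. Then $z(P+\tau)=c(c-w)/z^2$. For $P\notin D_p$ and the right sign of $c$, this has absolute value $|2a^2/z^2|$, so $P+\tau\in D_p$. If $p=2$, its valuation is $-1$ exactly when $v(z)=1$.
\end{proof}

At a cubic or sextic prime, every fibre satisfies the inequality of Lemma~\ref{L:outside} or its mirror image. So $X(K)=D_p$ at such a prime unless $d$ is a square.

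Now let $d=1$. A point $(1:0:z:w)\in X_\infty(K)$ with $zw\ne0$ and $g(a/z)\neq0$ comes from the conic $C_{a/z}$, which is of the second kind. At this point $\xi\in\{0,\infty\}$, so a conic move can start there. We call the two points with this value of $z$ the \defi{ends} of $C_{a/z}$.

\begin{lemma}\label{L:ends}
Let $p$ be $2$, $3$ or cubic, and let $d=1$. Starting from the points of $X_\infty(K)$ in any neighbourhood of $O$, conic moves and passage to limits reach:
\begin{enumerate}
\item all ordinary $K$-points of the curves $2y^2z=a^2x^4$ and $z=\pm xy$;
\item all points $(1:0:z:w)$ with $|z|<|2||a|^{2/3}$, and their mirror images;
\item for odd $p$, all points outside $D_p$ with $|by^3|\ne|ax^3|$.
\end{enumerate}
If $p=2$ and we start from all of $X_0(K)\cup X_\infty(K)$, they reach every point outside $D_2$.
\end{lemma}

\begin{proof}
(1) As the ends tend to $O$, we have $u\to0$. On the branch $r\to y$, formula~\eqref{E:eR} gives $z\to a^2x^4/(2y^2)$. At $(x,y)=(0,1)$ it gives points of $X_0(K)$ with $z$ nonzero and arbitrarily small. Next, ends on $X_\infty$ with $z\to0$ belong to conics with $u\to\infty$. On these $r\sim\pm u^2x$, so $z\to\mp xy$. We apply the mirror image of this to the points just found on $X_0$.

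(2) Take $x=1$ and $z=y$ with $0<|y|<|a|^{2/3}$. The finite root $u$ of~\eqref{E:quadratic} satisfies
\[
a/u=2y\,(a^2+y^3)/(a^2-2y^3).
\]
Then $|u|^3>|a|$, so $f(u)=u^4(1+2a/u^3)$ is a square. Moreover $(\xi-\xi^{-1})^2=4f/(gy^2)$ has absolute value $|a^2/y^3|>1$, so $|\xi|\ne1$. A conic move therefore leads to the ends $z=a/u$. As $y$ varies, these values fill the required punctured disc. The curve $z=xy$ is its own mirror image, so the mirror statement follows too.

For the remaining assertions, let $P\notin D_p$ be a general point. By symmetry we may assume that $x=1$, and either that $|y|<|a|^{2/3}$, or that $p=2$ and $y$ is a unit. In the first case $|z|<|a|^{2/3}$. In the second case $z$ is a unit, by reduction modulo $8$. Rescale over $\C_p$ so that $a=1$. In both cases the constant term of~\eqref{E:quadratic} is then a unit, and the other two coefficients have positive valuation. So the roots satisfy $|u|^3>|a|$. Hence $P$ comes from a conic of the second kind whose ends have $|z|<|a|^{2/3}$. For odd $p$, these ends are reached by (2).
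\end{proof}

\begin{lemma}\label{L:three}
Let $p=3$, and let $x$ and $y$ be units. Then $X_t(K)\cong\Z/2\Z\times\Z_3$, and $D_3\cap X_t=3\Z_3$. One of the points with $z=\pm xy$ generates $\Z_3$. A point with $z=x^4/(2y^2)$ is the sum of the point of order $2$ and a generator of $\Z_3$.
\end{lemma}

\begin{proof}
The curve is $w^2=2z^3+c$ with $c\equiv2\bmod9$. Its reduction has type III, with singular point at $z\equiv-1$. It has no $3$-torsion over $K$, since neither $c$ nor $-3c$ is a square. This gives the group structure. The generators of $\Z_3$ are the points with $z\equiv1\bmod3$, and one of $\pm xy$ satisfies this congruence.

The point with $z=x^4/(2y^2)\equiv-1$ has $w=\pm(x^6+2y^6)/(2y^3)$, of valuation $1$. By~\eqref{E:dup}, its double has $z\equiv1$.
\end{proof}

\subsection{The prime 79}
The equation of $X$ can be written as $dw^2-(ax^3\pm by^3)^2=2(z^3\mp x^3y^3)$. Hence the algebras
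\[
\sA_\pm=\bigl(d,\ (z^2\pm xyz+x^2y^2)/z^2\bigr)
\]
lie in $\Br X$. They vanish at $O$.

\begin{lemma}\label{L:79}
Let $T=\{79\}$. Then $D_{79}\ne X(\Q_{79})$, and $D_{79}$ is the set on which both $\sA_+$ and $\sA_-$ vanish. Every point outside $D_{79}$ has $|x|=|y|$.
\end{lemma}

\begin{proof}
Both algebras vanish on $D_{79}$, and $(1:1:-1:0)\notin D_{79}$. For any point outside $D_{79}$, take $(x,y)$ primitive. Then $z$ is integral and $2z^3+x^6+y^6\equiv0\bmod79$. The sixth powers $\sigma\in\F_{79}^*$ are listed below; the cubes are the $\pm\sigma$.
\[
\begin{array}{c|ccccccccccccc}
\sigma&1&8&10&18&21&22&38&46&52&62&64&65&67\\ \hline
(1+\sigma)/2&1&44&45&49&11&51&59&63&66&71&72&33&34
\end{array}
\]
As $2$ is not a cube, $x$ and $y$ are units. For $\sigma=(y/x)^6$ the number $(1+\sigma)/2$ must be a cube, so $\sigma\in\{1,62,65\}$. Thus $s=z/(xy)$ satisfies $s^6=(1+\sigma)^2/(4\sigma)\in\{1,52\}$. It follows that $\pm s$ is one of
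\[
1,\ 22,\ 23,\ 24,\ 25,\ 32 .
\]
One of $s^2\pm s+1$ is then equal to $3,33,33,48,48,30$, respectively. None of these is a square modulo $79$, since $3$ is not, while $10\equiv22^2$, $11\equiv13^2$ and $16$ are. As $v(d)=1$, one of $\sA_\pm$ is nonzero at the point.
\end{proof}

\section{Weak approximation and its failure}\label{S:proofs}

\subsection{Quadratic twists}\label{S:twists}

\begin{proof}[Proof of Theorem~\ref{T:twists}]
We may take $d$ to be a squarefree integer, and we use the model $dw^2=z^3+x^6+y^6$.

Suppose that $d\ne1,-3$. The Picard rank is $1$ by Lemma~\ref{L:rank}. The identity
\[
y^6-dw^2=-(z+x^2)(z^2-zx^2+x^4)
\]
shows that
\[
\sA=\bigl(d,-(z+x^2)/x^2\bigr)=\bigl(d,(z^2-zx^2+x^4)/z^2\bigr)
\]
lies in the Brauer group of the surface. This is the algebra in the statement. It vanishes at $O$, so we need one local point at which it does not.

If $d$ is even, take the $2$-adic point $(2:1:-\sqrt[3]{65}:0)$. There $\sA=(d,5)\ne0$. At $(1:0:-1:0)$ we have $\sA=(d,3)$; this is the value used in~\cite{VA}. So we may assume that $d$ is odd and that $(d,3)=0$ in $\Br\Q$. This excludes $d=-1$ and $d=3$. Hence $d$ has a prime factor $p\ge5$, and $3$ is a square modulo $p$.

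It suffices to find $c,y\in\F_p$ with $y^6=c^3-1$ such that $c-1$ is not a square. Such a pair lifts to a $\Q_p$-point $(1:y:-c:0)$, at which $\sA=(d,c-1)\ne0$. Let $m=\gcd(6,p-1)$, so that every $m$th power in $\F_p$ is a sixth power. Let $\varepsilon$ be a nonsquare. The curve
\[
y^m=c^3-1,\qquad\varepsilon s^2=c-1
\]
is a geometrically connected \'etale double cover of $y^m=c^3-1$. Its genus is $1$ if $m=2$ and $7$ if $m=6$. It has no rational point above $c=1$ or $c=\infty$, because the cover is also given by $\varepsilon s^2=c^2+c+1$. The Weil bound provides a rational point unless $p\equiv1\bmod12$ and $p<196$. The remaining primes are covered by the following table.
\[
\begin{array}{c|ccccccccc}
p&13&37&61&73&97&109&157&181&193\\ \hline
c&3&3&-6&8&35&45&62&48&-18\\
y&0&4&8&0&0&0&1&0&3
\end{array}
\]

Now let $d=1$ or $-3$. The Galois action on the geometric Picard group factors through the group $S_3$ of $\Q(\sqrt{-3},\sqrt[3]2)$. We show that $H^1$ vanishes on both Sylow subgroups, so that every Brauer class is constant.

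The real locus is connected, because $z$ is a continuous function of $x,y,w$. By Comessatti's theorem~\cite{Com}, the surface is rational over $\R$. This handles complex conjugation. Over $\Q(\sqrt{-3})$ we may take $d=1$. The six curves $(z,w)=(-\omega x^2,y^3)$ and $(-\omega y^2,x^3)$, where $\omega^3=1$, give two orthogonal root systems of type $A_2$. So the Picard rank is at least $5$, and a minimal model is a del Pezzo surface of degree at least $4$. For such a surface $H^1$ has no $3$-torsion~\cite[Theorem~4.1]{Corn}.
\end{proof}

\subsection{Main Theorem}
Assume (a) and (b). Let $S$ be any finite set of primes that contains all the primes that are not good. We first find one suitable point of $Z$.

\begin{lemma}\label{L:start}
There is a tuple $(P_p)\in Z$ of ordinary points $P_p\in D_p$ such that:
\begin{enumerate}
\item $P_2$ and $P_3$ lie on $X_\infty$;
\item $xy\ne0$ at $P_p$ for $p\ge5$;
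\item $P_p$ has type $(1/6,5/6)$ if $p$ is sextic.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a sextic prime, since $d\ne\pm1,\pm79$. So $Q$ has infinite order. Let $R_0\in Y_\infty(\Q)$ satisfy $\pi(e,R_0)=Q$. Then $\pi(R_0,R_0)=2Q$ and $\pi(e,n_0*R_0)=n_0Q$. The conics through $R_0$ and through $n_0*R_0$ are smooth. Indeed, their coordinates $u$ are finite with $f(u)\ne0$, and $g(u)\neq0$ because $a/2$ is not a $2$-adic cube. Let $C$ be the conic through $R_0$.

For each $p\in S$ we will choose $R_p\in C(\Q_p)$, and then a $\Q_p$-point $R'_p$ on the conic through $n_0*R_p$. We put $P_p=3\pi(R'_p,R'_p)$.

If $p=2$ or $3$, take $R_p=R_0$ and $R'_p=n_0*R_0$. If $p$ is cubic or $p\in T$, take $R_p=R_0$, and take $R'_p$ near $n_0*R_0$ with $y\ne0$. In these cases $P_p\in D_p$ by Lemmas~\ref{L:outside} and~\ref{L:79}.

If $p$ is sextic, take $R_p=R_0$. The point $n_0Q$ generates $X_\infty(K)$, so it has $i=1/6$. With $x=1$ and $v(a)=2$, its conic has $v(u)=1$, $v(f)=3$ and $v(g)=0$, and $f/d$ is a square. This conic has a point $R'_p$ with $v(y)=2$. Formula~\eqref{E:double} gives $v(z)=1$, so the type is $(1/6,5/6)$.

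Let $p$ be good. Suppose first that $C$ reduces to two conjugate lines. Then $R_0$ reduces to their intersection, where $r=0$. So $2Q\in D_p$, and we choose as for a cubic prime. Otherwise, Lemma~\ref{L:split} gives $R_p$ such that $n_0*R_p$ lies on a conic of the first kind. Lemma~\ref{L:central} then gives $R'_p$.

Apply weak approximation on $C$ to find $R\in C(\Q)$ near all the $R_p$. Apply it again on the conic through $n_0*R$, to find infinitely many rational points $R'$ near all the $R'_p$. The points $3\pi(R',R')$ lie in $\calP$ and are near $(P_p)$. They have infinite order on their fibres, by Lemma~\ref{L:fibre}. Their multiples by integers close to $1$ in $\Zhat$ form a Zariski dense set.
\end{proof}

\begin{proposition}\label{P:finite}
The set $Z$ contains $\prod_{p\in T}D_p\times\prod_{p\in S\setminus T}X(\Q_p)$.
\end{proposition}

\begin{proof}
We maintain sets $A_p$ with $\prod_pA_p\subset Z$, starting with the points of Lemma~\ref{L:start}. Since $Z$ is closed, it is always enough to reach a dense subset of the new $A_p$.

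Call a multiplier \defi{$p$-local} if its components away from $p$ are $1$. When we work at $p$, the sets $A_{p'}$ with $p'\ne p$ are retained for one of the following reasons.
\begin{itemize}
\item Conic moves do not affect $p'$.
\item A $p$-local fibre move fixes the points of $D_{p'}$, by Lemma~\ref{L:fibre}.
\item A $p$-local curve move can be made to fix any point of $D_{p'}\setminus\{O\}$ when $p'$ is odd, by Lemma~\ref{L:scale} and its mirror image. It also fixes the ordinary points of $X_\infty(\Q_2)$. These lift to $W(\Q_2)$ because $Y$ has a section over $\Q_2$, and the lifts have $y=0$.
\item A move with multiplier in $\Zhat^*$ retains a factor $A_{p'}=X(\Q_{p'})$. Indeed, such a multiplier permutes the ordinary points, or the points of $W(\Q_{p'})$. The image of $W(\Q_{p'})$ is dense in this factor, by the definition of $Z$.
\end{itemize}
All multipliers used at $p$ are $p$-local unless we say otherwise.

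\emph{Step 1: $A_p=D_p$ for $p\ge5$.} We treat these primes one at a time. Fibre moves add any $(k,k)$ to the type of $P_p$. For large $k$, both Lemma~\ref{L:scale} and its mirror image apply. So we reach every type with $i$ and $j$ large, and by Corollary~\ref{C:type} we reach a neighbourhood of $O$. By Lemma~\ref{L:central}, conic moves now lead to every central type except $(1/6,5/6)$. When that type occurs, it is the type of $P_p$. Every other type comes from a central one by increasing its larger entry, as Lemma~\ref{L:scale} allows. Apply Corollary~\ref{C:type} again.

\emph{Step 2: replace $P_2$ by a generator of $D_2\cap X_\infty$.} The multiples of $P_2$ fill a neighbourhood of $O$ in $X_\infty(\Q_2)$. By Lemma~\ref{L:ends} we reach $(1:2:2:9)$. The multiplier with $\gamma_2=0$ takes this to a point with $(x,y,z)=(1,2,0)$, by Lemma~\ref{L:outside}. There~\eqref{E:quadratic} reads $4u^2+32u-1=0$, so $v(u)=-1$ and $f(u)$ is a square. Also $(\xi-\xi^{-1})^2=f/g$ has valuation $-2$, so $|\xi|\ne1$. A conic move leads to an end $z=1/u$, which generates $X_\infty(\Q_2)$ by Lemma~\ref{L:outside}.

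Now apply the $3$-local fibre move with $\gamma_3=3$. It gives a generator of $D_2\cap X_\infty$. It also triples $P_3$, which remains an ordinary point of $D_3\cap X_\infty$.

\emph{Step 3: $A_3=D_3$.} From the multiples of $P_3$ we reach $(1:1:1:2)$, by Lemma~\ref{L:ends}. Its triple has type $(1,1)$, by Lemma~\ref{L:three}. Lemmas~\ref{L:fibre} and~\ref{L:scale} lead to all types, and Corollary~\ref{C:type} gives all of $D_3$.

\emph{Step 4: $A_2=D_2$.} By Lemma~\ref{L:fibre}, it suffices to reach a point with $(x,y)$ primitive and $v(z)=-1$ on every fibre. We already reach all of $D_2\cap X_\infty$. This includes the ends of $C_{10}$, since $f(10)=4\cdot2505$ is a square. For $y=1$, this conic and its image are given by
\begin{equation}\label{E:ten}
r^2=10020x^2+2001,\qquad z=(10x^2+1-r)/100 .
\end{equation}
For every even $x$ there is a solution with $r\equiv-1\bmod8$, and it has $v(z)=-1$. This settles the fibres with $x$ even, including $X_0$. The mirror image then settles those with $y$ even. When $x$ and $y$ are odd, use $z=x^4/(2y^2)$ from Lemma~\ref{L:ends}.

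\emph{Step 5: $A_3=X(\Q_3)$, and then $A_2=X(\Q_2)$.} At $3$, Lemma~\ref{L:ends}(3) covers the fibres with $|x|\ne|y|$. The others are covered by fibre moves from the points of Lemma~\ref{L:ends}(1), by Lemma~\ref{L:three}.

At $2$, by Lemma~\ref{L:ends}, we only need the points of $X_0$ and $X_\infty$ with $v(z)=1$. Taking $x=0$ and $r\equiv1\bmod8$ in~\eqref{E:ten} gives such a point and its negative. Unit multipliers give the others on $X_0$, by Lemma~\ref{L:outside}. The mirror image gives those on $X_\infty$.

\emph{Step 6: $A_p=X(\Q_p)$ for good $p$.} Let $S_1$ be any set of good primes in $S$. At each $p\in S_1$, conic moves lead from $D_p$ to the images of all conics of the first kind, by Lemma~\ref{L:central}. Now make two curve moves, with the integers $\ell_1$ and $\ell_2$ as multipliers. We check what can be reached at each prime.

At $p\in S_1$ we reach all of $X(\Q_p)\setminus D_p$, by Proposition~\ref{P:good}. At the other primes $p\ge5$ with $p\ne\ell_1,\ell_2$, we retain $D_p$ by Lemma~\ref{L:scale}.

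Let $p=2$ or $3$. A general point is $\pi(e,R)$ with $fg\ne0$ at $R$. Lift it to $\{R_1,R_2\}$ with $R_1$ near $e$, as in the proof of Proposition~\ref{P:conic}. The modular invariant of $E$ has valuation $v(256)-2v(\lambda)$, and $v(\lambda)$ can be any large integer. So we can make this valuation negative and prime to $\ell_1\ell_2$. Over an extension of degree at most $2$, the Jacobian of $E$ is then a Tate curve. It has no point of order $\ell_1$ or $\ell_2$ over that field, which contains no roots of unity of these orders. Hence $[\ell_1]$ and $[\ell_2]$ permute $E(K)$, and we retain $X(K)$.

Let $p\in\{\ell_1,\ell_2\}$. By Lemma~\ref{L:scale} and its mirror image, we reach a point of every finite noncentral type, and of every finite type with $i,j\ge3$. Let $A_p$ be a set of such points.

The sets at the primes that are not good do not depend on $S_1$. Taking the union over all $S_1$ completes the step.

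\emph{Step 7: the cubic and sextic primes.} At $\ell_1$, and then at $\ell_2$, Corollary~\ref{C:type} gives all points of the types just listed. Lemma~\ref{L:central} and Corollary~\ref{C:type} then restore all of $D_p$, since these primes are cubic. Only conic moves and unit multipliers are used, so the other factors are retained.

If $d$ is not a square at a cubic or sextic prime, then $D_p=X(\Q_p)$. If it is a square, then $p$ is cubic, and Lemma~\ref{L:ends}(3) reaches the remaining points by conic moves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The Picard rank is $1$ by Lemma~\ref{L:rank}.

We next bring in the real place. Let $\Omega$ be a nonempty open subset of the product in Proposition~\ref{P:finite}. By Mazur's theorem, we may shrink $U_0$ so that its rational points are ordinary and of infinite order on their fibres. Each smooth $X_t(\R)$ is a circle. So for $P\in\calP\cap U_0\cap\Omega$, the multiples $nP$ with $n$ close to $1$ in $\Zhat$ lie in $\Omega$ and are dense in $X_t(\R)$. It remains to show that the values of $t$ on $\calP\cap U_0\cap\Omega$ are dense in $\PP^1(\R)$.

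Let $W_c\subset W(\R)$ be the open set where $u_1$ and $u_2$ are complex conjugates. There $\phi(u_1)\notin\R$, so $t\colon E(\R)\to\PP^1(\R)$ is an unramified double cover. Thus the open set $\pi(W_c)$ meets every real fibre, and we can choose $P$ in it. Choose a rational lift $\rho\in W_c$ of $P$ with $4\rho-H$ of infinite order. For $n$ close to $1$ in $\Zhat$, the points $[n]\rho$ lie above $\Omega$, and all but finitely many lie above $U_0$. They are dense in a component of $E(\R)$, and that component maps onto $\PP^1(\R)$.

Since $S$ was arbitrary, $\overline{X(\Q)}$ contains
\[
\Lambda=X(\R)\times\prod_{p\in T}D_p\times\prod_{p\notin T}X(\Q_p).
\]
This proves (1). Now let $T=\{79\}$. We have $\Lambda\subset X(\Aff_\Q)^{\Br}$, and $\sA_\pm$ vanish at $O$. So these algebras vanish at all local points at the places other than $79$. By Lemma~\ref{L:79}, it follows that $X(\Aff_\Q)^{\Br}\subset\Lambda\ne X(\Aff_\Q)$. This proves (2).

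Finally, we construct values of $a$. By weak approximation in $\Q$, choose $s\in\Q^*$ as follows. For $p\in\{2,3\}\cup T$, let $s\in(d/2)\Q_p^{*3}$ with $|s|$ large. For all other $p\le N$, let $v_p(s)=-1$. Put
\[
a=(ds^2-1)/2,\qquad Q=(z,w)=(a,as).
\]
For $p\in\{2,3\}\cup T$, the number $ds^2/2$ is a cube in $\Q_p$, and hence so is $a$. For the other $p\le N$, we have $v_p(a)=-2$ if $p\nmid d$ and $v_p(a)=-1$ if $p\mid d$. So (a) and the congruences in (b) hold.

If $7\mid d$, we also choose the residue of $7s$ modulo $7$ so that~\eqref{E:seven} fails after rescaling $a$. This is possible, because the left side divided by $7$ is congruent to a fixed unit times $(7s)^4$, which takes three values.

At each sextic prime, $Q$ has $i=-v_p(a)/6=1/6$. So it generates $X_\infty(\Q_p)$, by Lemmas~\ref{L:fibre} and~\ref{L:outside}. Thus (b) holds.

We may in addition require $v_p(s)=-1$ at any given prime $p>N$. Then $p$ ramifies in the splitting field of $X_{d,a}$, by~\cite[Proposition~5.1]{VA}. Hence these surfaces fall into infinitely many isomorphism classes.
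\end{proof}

\end{document}
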